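\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Xdeg}{X^{\mathrm{deg}}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\End}{\operatorname{End}}
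\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\essmin}{\operatorname{ess.min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[A Bogomolov bound for unlikely intersections]{Abelian schemes and a Bogomolov bound for unlikely intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA\to S$ be an abelian scheme over $\Qbar$, and let $X\subset\cA$ be a subvariety of any dimension that is not covered by anomalous subvarieties. We prove that the points of $X$ outside a proper closed subset stay at a definite N\'eron--Tate distance from all flat subgroup schemes of codimension greater than $\dim X$, except possibly those whose quotient is non-isotrivial of Picard number one. No such subgroup exists once $\dim X$ is at least the dimension of every simple factor of $\cA$. For products of constant and Hilbert--Blumenthal abelian schemes we prove finiteness outside the degeneracy locus, with no exceptions. These are Bogomolov-type extensions of a theorem of Barroero, Capuano, Ge and Tropeano, and they contain the theorem of DeMarco and Mavraki on curves in powers of an elliptic surface. The main ingredient is a rigidity theorem for the Betti measures of real endomorphisms, proved with the Gauss map of a conormal bundle.
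\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:\cA\to S$ be an abelian scheme of relative dimension $g$ over a smooth, irreducible, quasi-projective variety, all defined over $\Qbar\subset\C$. Fix a symmetric, relatively ample line bundle $L$ on $\cA$, rigidified along the zero section, and write $\hat h$ for the associated N\'eron--Tate height on the fibers. Let $h_S\ge0$ be the Weil height given by a projective embedding of $S$, and put $h(x)=\hat h(x)+h_S(\pi(x))$. Throughout, $X\subset\cA$ is an irreducible closed subvariety of dimension $d\geq1$, defined over $\Qbar$ and dominating $S$.

A subgroup scheme of codimension greater than $d$ is not expected to meet $X$. This article concerns a stronger expectation: most points of $X$ should not even come close to such a subgroup scheme, when distance is measured by $\hat h$.

\subsection{Heights and the distance to subgroup schemes}\label{intro heights}
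We first recall the degeneracy loci of Gao \cite{Gao:Betti}. Let $Y\subset\cA_\C$ be an irreducible closed subvariety with geometric generic point $\bar\eta$. Let $B_Y$ be the smallest abelian subvariety of $\cA_{\bar\eta}$ modulo which the tautological point is the sum of a torsion point and a $\C$-point of the constant part. Set
$$\delta(Y)=\dim B_Y-\dim Y.$$
For an integer $t$, the locus $\Xdeg(t)$ is the union of all $Y\subset X_\C$ with $\dim Y>0$ and $\delta(Y)<t$. It is Zariski closed \cite{Gao:Betti, Ge}. It is stable under $\operatorname{Aut}(\C/\Qbar)$, and so it is defined over $\Qbar$. We call $X$ {\bf non-anomalous} if $X\neq\Xdeg(g-d)$. For a curve in an abelian scheme without isotrivial part, this says only that $X$ lies in no flat subgroup scheme of positive codimension, even after a finite base change.

We call a flat subgroup scheme $\cH\subset\cA$ {\bf exceptional} if the geometric generic fiber of $\cA/\cH$ is non-isotrivial and has Picard number one. Such a quotient is simple. Our main result is the following.

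\begin{theorem}\label{main}
Let $\cA\to S$ be any abelian scheme over $\Qbar$, and assume that $X$ is non-anomalous. There are a constant $c>0$ and a dense Zariski open set $U\subset X$ such that
$$\hat h(x-y)\;\geq\;c\,\big(1+h(x)\big)$$
for every $x\in U(\Qbar)$ and every $y\in\cA_{\pi(x)}(\Qbar)$ that lies in a non-exceptional flat subgroup scheme of codimension greater than $d$.
\end{theorem}

An exceptional subgroup scheme of codimension greater than $d$ can exist only if $\cA$ has a non-isotrivial simple factor of Picard number one and of dimension greater than $d$. In every other case, Theorem \ref{main} covers all flat subgroup schemes of codimension greater than $d$.

For a smaller class of abelian schemes, we can drop the hypothesis on $X$ and identify the set to be removed. An abelian scheme is {\bf Hilbert--Blumenthal} if its endomorphism algebra contains a totally real field of degree equal to its relative dimension. Elliptic schemes are examples.

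\begin{theorem}\label{HB}
Assume that $\cA$ is isogenous to a fiber product of constant abelian schemes and Hilbert--Blumenthal abelian schemes. For every $X$ and every $t\geq1$, there is a constant $c>0$ with the following property. Only finitely many $x\in X(\Qbar)\setminus\Xdeg(t)$ satisfy
$$\hat h(x-y)\;<\;c\,\big(1+h(x)\big)$$
for some $y\in\cA_{\pi(x)}(\Qbar)$ in a flat subgroup scheme of relative dimension less than $t$.
\end{theorem}

The growth in $h(x)$ in these theorems is in substance the bounded height theorem of Ge \cite{Ge}, which extends that of Habegger \cite{Habegger}. The new assertion is that the distance does not tend to $0$ along points of bounded height.

\subsection{Motivation and context}
Points that lie \emph{on} subgroup schemes are the subject of Pink's conjecture \cite[Conjecture 6.1]{Pink}. For curves and flat subgroup schemes, the conjecture was proved by Habegger and Pila \cite{HP} and by Barroero and Capuano \cite{BC}, following the work of Masser and Zannier. For torsion points it is a theorem of Gao and Habegger \cite{GH}. Barroero, Capuano, Ge and Tropeano \cite[Theorem 1.2]{BCGT} recently showed that only finitely many points of $X\setminus\Xdeg(t)$ lie in flat subgroup schemes of relative dimension less than $t$. These proofs count rational points in o-minimal structures, and they say nothing about points at small positive distance from a subgroup.

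In a fixed abelian variety, small points are governed by the theorem of Ullmo and Zhang \cite{Ullmo, Zhang:Bogomolov}. Their method has been adapted to real endomorphisms in the recent proof of the abelian Zilber--Pink conjecture \cite{OpenAI}. In a non-isotrivial family one cannot subtract small points that lie in different fibers, and much less is known. DeMarco and Mavraki \cite[Theorem 1.2]{DM} proved the Bogomolov-type bound for curves in fibered powers of an elliptic surface; this is the case $d=1$, $t=g-1$ of Theorem \ref{HB} for such powers. K\"uhne \cite{Kuehne} treated small points on subvarieties of any dimension in products of elliptic schemes, and Nguyen-Dang \cite{ND} extended his result to semiabelian extensions of these products.

DeMarco and Mavraki were led to their theorem by a conjecture of Zhang \cite[\S4]{Zhang:ICM}. It predicts, for a simple family of dimension at least $2$ over a curve, that the regulator of a specialized group of sections is bounded below outside a finite set. Theorem \ref{main} has the following consequence for regulators.

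\begin{cor}\label{Gram}
Let $\cJ\to S$ be an abelian scheme of relative dimension $g_0$, and let $P_1,\dots,P_m$ be sections whose joint image in $\cJ^m$ is non-anomalous. Let $\lambda_1(s)\leq\dots\leq\lambda_m(s)$ be the eigenvalues of the N\'eron--Tate Gram matrix of $P_1(s),\dots,P_m(s)$. Fix $k\le m$ with $kg_0>\dim S$, and assume that $k\geq2$ or that $\cJ$ has generic Picard number at least $2$. Then there is a $c>0$ such that
$$\lambda_k(s)\geq c\,(1+h_S(s))$$
for all algebraic points $s$ of a dense Zariski open subset of $S$.
\end{cor}

Suppose that $S$ is a curve and $\cJ$ is geometrically simple and non-isotrivial. The hypothesis on the sections then says that they are independent over the geometric endomorphism ring. The case $k=2$ extends \cite[Theorem 6.1]{DM} from elliptic surfaces to all such $\cJ$. The case $k=1$ is Zhang's conjecture for these sections, in Picard number at least $2$.

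We do not know how to treat the exceptional subgroup schemes. Doing so would prove the relative Bogomolov conjecture of \cite{DGH} for a section of a non-isotrivial family of Picard number one over a curve, and we leave that conjecture open.

\subsection{Real endomorphisms and proof strategy}
The distance from $x$ to an abelian subscheme is measured by $\hat h(ex)$, where $e$ is an orthogonal projector in $\E=\End(\cA/S)\otimes\R$. The projectors form a compact set. As in \cite{Habegger, DM, Ge}, it therefore suffices to bound $\hat h(ex)$ from below for one real projector $e$ at a time.

Suppose that no such bound holds, and write $e=e_1+e_2$ as a sum of two nonzero projectors. This is where the Picard number enters. A sequence that is small for $e$ is small for $e_1+se_2$, for every $s>0$. By the equidistribution theorem of Yuan and Zhang \cite{YZ}, the normalized Betti volume forms $\mu_{e_1+se_2}$ on $X(\C)$ all coincide. We show that this almost never happens.

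\begin{theorem}\label{measures}
Assume that $X$ is non-anomalous. Let $e_1,e_2\in\E$ be nonzero, mutually orthogonal projectors whose sum $e$ has rank greater than $d$. If $\mu_{e_1+se_2}$ is independent of $s>0$, then $e_1$ and $e_2$ both have rank greater than $d$, and the Hodge filtration on the image of $e$ is constant.
\end{theorem}

The proof begins by separating holomorphic from antiholomorphic variables. This device is due to Andr\'e, Corvaja and Zannier \cite[\S5]{ACZ}, and it was applied to measures in \cite{DM, Kuehne, ND}. Together with monodromy, it confines the tangent spaces of the complexified Betti map to a linear section of a Grassmannian. If $e_2$ has rank at most $d$, it follows that the conormal vectors fill a small cone. The fibers of the Gauss map are then large, and by biduality they are affine spaces. This contradicts Gao's Ax--Schanuel theorem \cite{Gao:AS}. The model for this step is the fact that the conormal Gauss map of a subvariety of an abelian variety is dominant when the stabilizer is finite; compare \cite{FK}.

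\subsection{Example}
Let $\cJ\to S$ be non-isotrivial of relative dimension $g_0$, with geometric endomorphism ring $\Z$; for instance, take the universal principally polarized abelian variety. Put $\cA=\cJ^m$. A flat subgroup scheme cut out by $k$ independent integral linear relations has codimension $kg_0$, and it is exceptional exactly when $k=1$. So if $X$ is non-anomalous and $d\geq g_0$, then Theorem \ref{main} applies to every flat subgroup scheme of codimension greater than $d$. If $m\geq2$, the zero section is not exceptional. Hence points of small height are not Zariski dense in any non-anomalous $X\subset\cJ^m$ of dimension less than $mg_0$.

\subsection{Outline of the article}
Section \ref{endomorphisms} introduces real endomorphisms and their Betti maps. Section \ref{adelic} attaches an adelic line bundle to each real endomorphism and records the consequences for small points. In Section \ref{admissible section} we extract what we need from monodromy and functional transcendence. Theorem \ref{measures} is proved in Section \ref{measure section}. The proofs of Theorems \ref{main} and \ref{HB} and of Corollary \ref{Gram} are in Section \ref{final}.

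\section{Real endomorphisms and Betti maps}\label{endomorphisms}

\subsection{Notation}
In proving the theorems, we may replace $S$ by a connected finite \'etale cover and $X$ by a component of its preimage. We therefore assume that $\cA[3]$ is constant. Every endomorphism of the geometric generic fiber is then defined over $S$, and the largest isotrivial abelian subscheme of $\cA$ is a product $C\times S$.

Let $\Xt$ be the universal cover of the smooth locus of $X(\C)$. Over $\Xt$, the groups $H_1(\cA_{\pi(x)},\R)$ are identified with one vector space $H$ of dimension $2g$. It carries the Riemann form $\psi$ of $L$. We write $H^c\subset H$ for the homology of $C$.

For $x\in\Xt$, let $F_x$ be the kernel of $H_\C\to\operatorname{Lie}\cA_{\pi(x)}$. It varies holomorphically with $x$, and $H_\C=F_x\oplus\overline{F_x}$. Put
$$\ip{u}{u'}=\pm i\,\psi(u,\overline{u'}),$$
with the sign chosen so that this Hermitian form is positive definite on $\overline{F_x}$. It is negative definite on $F_x$, and the two subspaces are orthogonal. Since the form does not depend on $x$, we have
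\begin{equation}\label{transverse}
H_\C=F_x\oplus\overline{F_y}\qquad\text{for all }x,y\in\Xt.
\end{equation}

\subsection{Projectors}
The algebra $\E=\End(\cA/S)\otimes\R$ acts faithfully on $H$. It commutes with monodromy and preserves $H^c$ and each $F_x$. The Rosati involution $f\mapsto f^\dagger$ is the adjoint for $\ip{\cdot}{\cdot}$, so self-adjoint elements are diagonalizable with real eigenvalues. Let $|f|^2$ be the largest eigenvalue of $f^\dagger f$.

A {\bf projector} is an element $e\in\E$ with $e^2=e=e^\dagger$. Its {\bf rank} is $\frac12\dim eH$. We write $e'\leq e$ if $e'H\subset eH$; in that case $e-e'$ is a projector orthogonal to $e'$. The projectors form a compact subset of $\E$. An abelian subscheme $\cB$ determines a rational projector $e_\cB$ whose kernel is the homology of $\cB$. Its rank is the codimension of $\cB$, and its image is the homology of an abelian subscheme $\cB^\perp$ isogenous to $\cA/\cB$.

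The algebra $\E$ also acts on each space $\cA_s(\Qbar)\otimes\R$, and $\dagger$ is the adjoint for the N\'eron--Tate pairing. We set
$$h_f(x)=\hat h(fx).$$

\begin{lemma}\label{algebra}
The following hold.
\begin{enumerate}
\item For every $f\in\E$, there is a projector with image $fH$.
\item Two sufficiently close projectors are conjugate under $\E^\times$.
\item $h_{ff'}\leq|f|^2h_{f'}$ for all $f,f'\in\E$.
\item Let $\cH$ be a flat subgroup scheme with identity component $\cB$. Then $\hat h(x-y)\geq h_{e_\cB}(x)$ for all $y\in\cH_{\pi(x)}(\Qbar)$, with equality for some $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply to $ff^\dagger$ a real polynomial that is $0$ at $0$ and $1$ at the positive eigenvalues. For (2), the element $u=ee'+(1-e)(1-e')$ is close to $1$ and satisfies $eu=ue'$. For (3), note that $|f|^2-f^\dagger f$ is the square of a self-adjoint element. For (4), we have $e_\cB y=0$ in $\cA_{\pi(x)}(\Qbar)\otimes\R$, so the inequality follows from (3). Equality holds when $y\in\cB$ represents $(1-e_\cB)x$.
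\end{proof}

\subsection{The complexified Betti map}\label{Betti}
Choose a holomorphic logarithm of the tautological point over $\Xt$. Its value at $x$ is an element of $H_\C/F_x$, which we regard as an affine subspace $\Lambda_x\subset H_\C$ with direction $F_x$. The {\bf Betti map} $b:\Xt\to H$ sends $x$ to the unique real point of $\Lambda_x$. The deck group $\Gamma$ of $\Xt$ acts on $H$ by affine maps whose linear parts commute with $\E$, and $\Lambda_{\gamma x}=\gamma\Lambda_x$. For $f\in\E$, put $b_f=f\circ b$.

Fix a projector $e$ of rank $n$, and put $V=eH_\C$. The group $\Gamma$ acts affinely on $V$, viewed as a quotient of $H_\C$. Consider the complex manifold
$$\cX=\{(x,u):x\in\Xt,\ u\in e\Lambda_x\}$$
of dimension $n+d$, and the $\Gamma$-equivariant holomorphic map
$$\beta:\cX\to V,\qquad\beta(x,u)=u.$$
The differential of $\beta$ at $(x,u)$ is the identity on the vertical tangent space $eF_x$. So it induces a complex linear map
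$$D_{x,u}:T_x\Xt\to V/eF_x\cong e\overline{F_x}.$$
Let $\theta_x:T_x\Xt\to\operatorname{Hom}(eF_x,V/eF_x)$ be the derivative of $x\mapsto eF_x$. Then
\begin{equation}\label{affine}
D_{x,u+\xi}(\partial)=D_{x,u}(\partial)+\theta_x(\partial)\,\xi\qquad\text{for }\xi\in eF_x.
\end{equation}
Because $x\mapsto(x,b_e(x))$ is a smooth section of $\cX\to\Xt$, the map $D_{x,b_e(x)}$ is the differential of $b_e$, under the real isomorphism $eH\cong V/eF_x$. In particular, $db_e$ is complex linear, and we may speak of its complex rank. On an open set where this rank is constant, the fibers of $b_e$ are complex submanifolds.

The {\bf Betti form} $\omega_f=b_f^*\psi$ descends to a semipositive $(1,1)$-form on the smooth locus of $X(\C)$. Up to a fixed positive factor, its Hermitian form is $\partial\mapsto\ip{f\,db(\partial)}{f\,db(\partial)}$, where $db(\partial)$ is viewed in $\overline{F_x}$. Thus $\omega_f^d\not\equiv0$ if and only if $b_f$ is an immersion somewhere. By analyticity it is then an immersion on a dense open set, and we say that $b_f$ is {\bf generically immersive}.

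\section{An adelic line bundle for each real endomorphism}\label{adelic}

Fix a number field $K\subset\C$ over which $S$, $\cA$, $X$, $L$ and all endomorphisms are defined. We use the adelic line bundles on quasi-projective varieties of Yuan and Zhang \cite{YZ}. The next statement plays the role of \cite[Theorem 3.6]{DM}; see also \cite[\S2]{Ge}.

\begin{theorem}\label{bundle}
There is a smooth dense open set $U_0\subset X$ that carries, for each $f\in\E$, a nef adelic line bundle $\Lbar_f$ with height function $h_f$ and with curvature $\omega_f$ on $U_0(\C)$.
\end{theorem}

\begin{proof}
Shrink $S$ so that it is affine. Then $L$ is ample, and Tate's limit can be started from a nef model. By \cite[\S\S6.1--6.2]{YZ}, the limit is an adelic line bundle $\Lbar$ on $\cA$ with height $\hat h$, whose curvature is the Betti form. It is strongly nef, meaning that it is a limit of nef models.

Let $f_1,\dots,f_r$ be a basis of $\End(\cA/S)$, and put
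$$\Mbar_{ij}=\tfrac12\big((f_i+f_j)^*\Lbar-f_i^*\Lbar-f_j^*\Lbar\big).$$
For $f=\sum a_if_i$ with $a_i\in\Z$, we have $f^*\Lbar\cong\sum a_ia_j\Mbar_{ij}$ as adelic $\Q$-line bundles. Indeed, the underlying rigidified bundles agree by the theorem of the cube, and a symmetric rigidified bundle has only one adelic extension on which $[2]^*$ acts as multiplication by $4$ \cite[\S6.1]{YZ}. Hence $\sum a_ia_j\Mbar_{ij}$ is strongly nef for all $a\in\Q^r$, and it has the required height and curvature.

Choose a smooth dense open $U_0\subset X$ with a quasi-projective integral model $\mathcal U$ on which all the $\Mbar_{ij}$ are defined and have trivial underlying bundles. Then $\Mbar_{ij}$ is represented by an adelic divisor $\Dbar_{ij}$ whose underlying divisor on $\mathcal U$ is zero. Such a divisor is bounded above and below by multiples of a boundary divisor. So if $a\in\Q^r$ converges to a real vector, the divisors $\sum a_ia_j\Dbar_{ij}$ form a Cauchy sequence for the boundary topology. The space of adelic divisors is complete, and we define $\Lbar_f$ by the limit. A limit of strongly nef divisors is strongly nef. The height and the curvature of $\Lbar_f$ are given by the same quadratic expressions in $a$ as before, so they equal $h_f$ and $\omega_f$.
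\end{proof}

Let $\Mbar$ be a nef adelic line bundle on $U_0$. Its geometric degree is $\deg M=\int_{U_0(\C)}c_1(\Mbar)^d$ \cite[Lemma 5.4.4]{YZ}. When this is positive, we have the following results from \cite[\S\S5.3--5.4]{YZ}.
\begin{itemize}
\item \emph{Height inequality.} For every adelic line bundle $\Mbar'$, there are $c_1,c_2>0$ such that $h_{\Mbar}\geq c_1h_{\Mbar'}-c_2$ on a dense Zariski open set.
\item \emph{Fundamental inequality.} The essential minimum of $h_{\Mbar}$ is at least the non-negative number $\Mbar^{d+1}/((d+1)\deg M)$.
\item \emph{Equidistribution.} If $h_{\Mbar}$ tends to this number along a generic sequence, then the Galois orbits over $K$ equidistribute on $U_0(\C)$ with respect to $c_1(\Mbar)^d/\deg M$.
\end{itemize}
Here a sequence is generic if each proper closed subset contains only finitely many of its terms. The essential minimum $\essmin$ is the supremum, over dense Zariski open sets, of the infimum of the height. When $b_f$ is generically immersive, we put
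$$\mu_f=\omega_f^d\Big/\int_{U_0(\C)}\omega_f^d.$$

\begin{proposition}\label{dichotomy}
Let $e$ be a projector for which $b_e$ is generically immersive.
\begin{enumerate}
\item If $\essmin h_e>0$, then $h_e\geq c\,(1+h)$ on a dense Zariski open subset of $X$, for some $c>0$.
\item If $\essmin h_e=0$, and if $e=e_1+e_2$ is a sum of orthogonal projectors, then $\mu_{e_1+se_2}$ is independent of $s>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), we have both $h_e\geq\epsilon>0$ and $h_e\geq c_1h-c_2$ on a dense open set. A suitable convex combination of these inequalities gives the claim.

In case (2), choose a generic sequence along which $h_e\to0$. Put $f=e_1+se_2$. Since $f=fe$, Lemma \ref{algebra}(3) gives $h_f\to0$ along the same sequence. Since $f$ is invertible on $eH$, the map $b_f$ is generically immersive. The fundamental inequality gives $\Lbar_f^{d+1}=0$, so the Galois orbits equidistribute with respect to $\mu_f$. The orbits do not depend on $s$.
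\end{proof}

\section{Monodromy and Ax--Schanuel}\label{admissible section}

\subsection{Two results on weakly special closures}
Let $\mathfrak H$ be the Siegel space of $(H,\psi)$, viewed as an open subset of the Grassmannian of Lagrangian subspaces $F\subset H_\C$. Let $\pr:\mathfrak X\to\mathfrak H$ be the bundle with fiber $H_\C/F$ over $F$. It is open in an algebraic variety, where we take Zariski closures, and it uniformizes a universal abelian variety $\mathfrak A$. The modular map $\iota:\cA\to\mathfrak A$ lifts to the map $\Xt\to\mathfrak X$ given by $x\mapsto\Lambda_x$.

For an irreducible subvariety $Y$ of $\mathfrak A$, let $Y^{\mathrm{ws}}$ be the smallest weakly special subvariety containing it. This is the image of an orbit of the connected algebraic monodromy group, and its relative dimension is $\dim B_Y$; see \cite[\S8]{Gao:AO} and \cite[\S5]{Gao:Betti}. The description rests on Andr\'e's normality theorem \cite[Theorem 1]{Andre}. We use it in the following form.

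\begin{theorem}[Andr\'e, Gao]\label{monodromy}
Let $H_X\subset H$ be the homology of $B_X$. The Zariski closure of the image of $\Gamma$ in the affine group of $H$ contains the translations by $H_X$.
\end{theorem}

By the definition of $B_X$, the Betti map is constant modulo $H_X$. The second result is the weak Ax--Schanuel theorem.

\begin{theorem}[{Gao \cite[Theorem 3.5]{Gao:AS}}]\label{AS}
Let $Z\subset\mathfrak X$ be a connected, locally closed complex submanifold, and let $Y$ be the Zariski closure of its image in $\mathfrak A$. Then
$$\dim Z^{\Zar}+\dim Y\geq\dim Z+\dim Y^{\mathrm{ws}}.$$
\end{theorem}

The image of $Y^{\mathrm{ws}}$ in the moduli space is weakly special, so its lifts to $\mathfrak H$ are algebraic. Its dimension is therefore at least $\dim\pr(Z)^{\Zar}$, and Theorem \ref{AS} gives
\begin{equation}\label{relative AS}
\delta(Y)+\dim Z\;\leq\;\dim Z^{\Zar}-\dim\pr(Z)^{\Zar}.
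\end{equation}

\begin{lemma}\label{linear}
Let $e$ be a projector of rank $n$, and let $R\subset eH_\C$ be an affine subspace. Let $\Delta\subset\Xt$ be a connected complex submanifold such that $e\Lambda_x$ meets $R$ for all $x\in\Delta$. Then the Zariski closure $Y\subset X_\C$ of the image of $\Delta$ satisfies
$$\delta(Y)\leq g-n+\dim R-\dim\Delta.$$
\end{lemma}

\begin{proof}
Shrinking $\Delta$ does not change $Y$. So we may assume that $\Delta\to\mathfrak X$ is a submersion onto a connected submanifold $Z$. Let $Y'$ be the closure of $\iota(Y)$. The fibers of $\iota|_Y$ have local dimension at least $\dim\Delta-\dim Z$ along the image of $\Delta$, which is Zariski dense. Since $\dim B_{Y'}=\dim B_Y$, it follows that
$$\delta(Y)+\dim\Delta\leq\delta(Y')+\dim Z.$$
Now $Z$ lies in the constructible set of pairs $(F,\,u\bmod F)$ with $F\in\pr(Z)^{\Zar}$ and $eu\in R$. Every such $F$ is stable under $e$, and $(1-e)F$ has codimension $g-n$ in $(1-e)H_\C$. So the fibers of this set over $\pr(Z)^{\Zar}$ have dimension at most $g-n+\dim R$. The lemma follows from \eqref{relative AS}, applied to $Z$ and $Y'$.
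\end{proof}

\subsection{Admissible projectors}
We call a nonzero projector $e$ {\bf admissible} for $X$ if it has the following two properties.
\begin{enumerate}
\item[(T)] The Zariski closure of the image of $\Gamma$ in the affine group of $eH_\C$ contains all translations.
\item[(L)] There is a proper Zariski closed set $X_0\subset X$ with this property: if $e\Lambda_x$ meets a fixed affine line as $x$ runs over a holomorphic disc in $\Xt$, then the disc is constant or lies over $X_0$.
\end{enumerate}
Property (L) implies that $b_e$ is generically immersive. Otherwise, its fibers would contain non-constant discs through every point of some open set.

\begin{proposition}\label{admissible}
Let $e$ be a projector of rank $n$.
\begin{enumerate}
\item If $X\neq\Xdeg(t)$ and $n>g-t$, then there is an admissible projector $e'\leq e$.
\item If $X$ is non-anomalous, then $db_e$ has generic complex rank $\min(n,d)$. If moreover $n>d$, then $e$ is admissible.
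\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply Lemma \ref{linear} with $\dim R=\dim\Delta=1$. It gives $\delta(Y)\leq g-n<t$, so $e$ satisfies (L) with $X_0=\Xdeg(t)$.

Let $e'\leq e$ be the projector with image $eH_X$, which exists by Lemma \ref{algebra}(1). Since $X\neq\Xdeg(t)$, we have $\dim B_X\geq t+d>g-n$, so $e'\neq0$. The projectors $e$ and $e'$ agree on $H_X$. Thus $e'H_X=e'H$, and (T) holds for $e'$ by Theorem \ref{monodromy}. For the same reason, $(e-e')b$ is a constant $u_0$. If $e'\Lambda_x$ meets a line $R$, then $e\Lambda_x$ meets the line $R+u_0$. So $e'$ satisfies (L).

(2) Suppose that the generic rank is $r<\min(n,d)$. Choose a point of $\Xt$ where the rank is $r$ and which does not lie over $\Xdeg(g-d)$. The fiber of $b_e$ through it is locally a complex submanifold $\Delta$ of dimension $d-r>0$. Lemma \ref{linear}, with $R$ a point, gives $\delta(Y)\leq g-n-d+r<g-d$. This contradicts the choice of the point.

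If $n>d$, apply the proof of (1) with $t=g-d$. There $\dim B_X=g$, so $e'=e$.
\end{proof}

\section{Equality of measures}\label{measure section}

We prove a more general form of Theorem \ref{measures}, which we will also apply to products of copies of $X$.

\begin{theorem}\label{rigidity}
Let $e$ be admissible for $X$, and write $e=e_1+e_2$ as a sum of orthogonal projectors with $e_2\neq0$. Assume that $\mu_{e_1+se_2}$ is independent of $s>0$.
\begin{enumerate}
\item The map $b_{e_2}:\Xt\to e_2H$ is nowhere a submersion.
\item If $b_{e_1}$ and $b_{e_2}$ are both generically immersive, then $eF_x$ is independent of $x$.
\end{enumerate}
\end{theorem}

\subsection{Pl\"ucker vectors}
We use the notation of \S\ref{Betti}. Let $n_i$ be the rank of $e_i$, and put $V_i=e_iH_\C$. For $z=(x,u)\in\cX$, let
$$p(z)\in\textstyle\bigwedge^{n+d}V$$
be the image under $d\beta$ of a generator of $\det T_z\cX$. Strictly speaking, $p$ is a holomorphic section of $\bigwedge^{n+d}V$ twisted by the canonical bundle of $\cX$. The twist is harmless, because our identities are homogeneous in $p$. When $x$ is fixed, we fix generators $\phi$ of $\det(eF_x)$ and $\tau$ of $\det T_x\Xt$, and we write
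\begin{equation}\label{Plucker}
p(x,u)=\phi\wedge w(x,u),\qquad w(x,u)=\big(\textstyle\bigwedge^dD_{x,u}\big)(\tau)\in\bigwedge^d e\overline{F_x}.
\end{equation}
By \eqref{affine}, this is a polynomial in $u$.

For $0\leq k\leq d$, denote by $q\mapsto q_k$ the projection of $\bigwedge^{n+d}V$ to its summand
$$\textstyle\bigwedge^{n_1+d-k}V_1\otimes\bigwedge^{n_2+k}V_2.$$
Then $p_k=\phi\wedge w_k$, where $w_k$ is the component of $w$ in $\bigwedge^{d-k}e_1\overline{F_x}\otimes\bigwedge^ke_2\overline{F_x}$. We extend $\ip{\cdot}{\cdot}$ to exterior powers; the summands above are mutually orthogonal.

Call $z$ {\bf real} if $z=(x,b_e(x))$. At a real point, the density of $\omega_{e_1+se_2}^d$ is a positive multiple of $\sum_ks^{2k}\ip{w_k}{w_k}$, and the multiple does not depend on $s$. By hypothesis, the ratio of this density to its value at $s=1$ is independent of $x$. Compare the coefficients of $s^{2k}$, and multiply by $\ip{\phi}{\phi}$. We obtain constants $a_k\geq0$ such that
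\begin{equation}\label{real identity}
\ip{p_k(z)}{p_k(z)}=a_k\,\ip{p(z)}{p(z)}\qquad\text{for all real }z.
\end{equation}
Note that $a_k>0$ as soon as $w_k\neq0$ at one real point.

Let $\cP\subset\bigwedge^{n+d}V$ be the linear span of the vectors $p(z)$, over all $z\in\cX$.

\subsection{Proof of Theorem \ref{rigidity}}
There are four steps. The first two show that $q\mapsto q_k$ is injective on $\cP$ whenever $a_k>0$. The last two deduce the two assertions of the theorem.

\medskip
\noindent{\bf Step 1: Separation of variables.}
Define a Hermitian form by $\Phi(q,q')=\ip{q_k}{q'_k}-a_k\ip{q}{q'}$. We claim that $\Phi$ vanishes on $\cP\times\cP$.

Let $x,y\in\Xt$. By \eqref{transverse}, the affine spaces $e\Lambda_x$ and $\overline{e\Lambda_y}$ meet in a single point $v(x,y)$. It is holomorphic in $x$ and antiholomorphic in $y$, and the same is true of
$$\Psi(x,y)=\Phi\Big(p\big(x,v(x,y)\big),\ p\big(y,\overline{v(x,y)}\big)\Big).$$
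Since $v(x,x)=b_e(x)$, identity \eqref{real identity} says that $\Psi$ vanishes on the diagonal. Hence $\Psi\equiv0$.

Now fix $x$ and $y$. Let $\Omega$ be the set of affine automorphisms $\gamma$ of $V$ whose linear part $A_\gamma$ satisfies $V=A_\gamma(eF_x)\oplus e\overline{F_y}$. This set is Zariski open. By \eqref{transverse}, it contains the image of $\Gamma$ and all translations. For $\gamma\in\Omega$, there are unique points $u\in e\Lambda_x$ and $u'\in e\Lambda_y$ with $\gamma u=\overline{u'}$. Both $u$ and $\overline{u'}$ are regular functions of $\gamma$. Therefore
$$\gamma\longmapsto\Phi\big(A_\gamma\,p(x,u),\ p(y,u')\big)$$
is a regular function on $\Omega$.

For $\gamma\in\Gamma$, the equivariance of $\beta$ shows that $A_\gamma\,p(x,u)$ and $p(\gamma x,\gamma u)$ differ by a nonzero scalar. The value of our function at $\gamma$ is then a multiple of $\Psi(\gamma x,y)=0$. By (T), the function vanishes at all translations. Every pair $(u,u')$ arises from a translation, namely the one by $\overline{u'}-u$. This proves the claim.

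\medskip
\noindent{\bf Step 2: The form $\ip{\cdot}{\cdot}$ is non-degenerate on $\cP$.}
The space $\bigwedge^{n+d}H_\C$ underlies a polarized variation of Hodge structure on the smooth locus of $X$, and $\cP$ is stable under its monodromy. We use Deligne's semisimplicity theorem and the theorem of the fixed part \cite[\S4]{Deligne}.

By semisimplicity, $\cP$ is the kernel of an endomorphism $\alpha$ of $\bigwedge^{n+d}H_\C$ that commutes with monodromy. By the theorem of the fixed part, the Hodge components $\alpha^{r,-r}$ of $\alpha$ do not depend on the point $x$ at which they are computed. By \eqref{Plucker}, each vector $p(x,u)$ has pure Hodge type at $x$. As it is killed by $\alpha$, it is killed by every $\alpha^{r,-r}$. Consequently
$$\cP=\bigcap_r\ker\alpha^{r,-r}.$$
So $\cP$ is the direct sum of its intersections with the Hodge components $\bigwedge^iF_x\otimes\bigwedge^j\overline{F_x}$, at any $x$. These components are mutually orthogonal, and the form is definite on each. The form is therefore non-degenerate on $\cP$.

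Combining this with Step 1, we conclude:
\begin{equation}\label{injective}
\text{if $a_k>0$, then $q\mapsto q_k$ is injective on $\cP$.}
\end{equation}

\medskip
\noindent{\bf Step 3: The Gauss map.}
To prove (1), suppose that $b_{e_2}$ is a submersion somewhere. It is then a submersion at some point where $b_e$ is an immersion. At that point $w_{n_2}\neq0$, and so $a_{n_2}>0$.

Let $\mathcal G$ be the set of $(n+d)$-dimensional subspaces $T\subset V$ with $\det T\subset\cP$. It is a closed subset of the Grassmannian. By \eqref{injective}, for each $T\in\mathcal G$ the line $\det T$ has a nonzero component in $\bigwedge^{n_1+d-n_2}V_1\otimes\det V_2$. This means that $T+V_1=V$. The union
$$\cN=\bigcup_{T\in\mathcal G}T^\perp\subset V^\vee$$
of the annihilators is a Zariski closed cone, because $\mathcal G$ is projective. No nonzero element of $\cN$ vanishes on $V_1$. It follows that
\begin{equation}\label{finite}
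\text{the restriction map $\cN\to V_1^\vee$ has finite fibers.}
\end{equation}

We now contradict \eqref{finite}. Let $\cX^\circ\subset\cX$ be the nonempty open set of points that do not lie over $X_0$ and at which $\beta$ is an immersion. The conormal bundle
$$\mathcal C=\{(z,\nu)\in\cX^\circ\times V^\vee:\nu\circ d\beta_z=0\}$$
is a complex manifold of dimension $\dim V=2n$. The Gauss map $\kappa(z,\nu)=\nu$ sends it into $\cN$. Restrict $\kappa$ to a small open set on which it is a submersion, with connected fibers, onto a submanifold $\cM\subset V^\vee$.

Consider the function $\varphi(z,\nu)=\nu(\beta(z))$ on this open set. Since $\nu\circ d\beta_z=0$, its derivative along a tangent vector $(\dot z,\dot\nu)$ is $\dot\nu(\beta(z))$. So $\varphi$ is constant on the fibers of $\kappa$, and $\varphi=\varphi_0\circ\kappa$ for a holomorphic function $\varphi_0$ on $\cM$. The same formula shows that $\beta$ maps the fiber $\kappa^{-1}(\nu)$ into the affine space
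$$R_\nu=\{u\in V:\dot\nu(u)=d\varphi_0(\dot\nu)\text{ for all }\dot\nu\in T_\nu\cM\}.$$
Both the fiber and $R_\nu$ have dimension $2n-\dim\cM$. As $\beta$ is an immersion, it is a local isomorphism from the fiber to $R_\nu$.

Fix a point $((x,u),\nu)$ of the fiber, and a line $R\subset R_\nu$ through $u$. A small disc in $R$ around $u$ lifts to the fiber. Its projection to $\Xt$ is a holomorphic disc through $x$ along which $e\Lambda_{x'}$ meets $R$. By (L), this disc is constant, and so $R\subset e\Lambda_x$. Thus the direction $(T_\nu\cM)^\perp$ of $R_\nu$ lies in $eF_x$. Equivalently,
$$T_\nu\cM\supset(eF_x)^\perp\supset(eF_x+V_1)^\perp.$$
The last space has dimension $n_2>0$ and restricts to zero on $V_1$. So the restriction map $\cM\to V_1^\vee$ is nowhere an immersion, and it has fibers of positive dimension. This contradicts \eqref{finite} and proves (1).

\medskip
\noindent{\bf Step 4: Two immersions.}
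Under the hypothesis of (2), choose any $x$ at which $b_{e_1}$ and $b_{e_2}$ are both immersions. Then $w_0$ and $w_d$ are nonzero at the real point over $x$, so $a_0>0$ and $a_d>0$.

Write $u=u_1+u_2$ with $u_i\in e_i\Lambda_x$. The map $e_iD_{x,u}$ depends only on $u_i$. Hence $p_0(x,u)$ is independent of $u_2$, and $p_d(x,u)$ is independent of $u_1$. By \eqref{injective}, the whole vector $p(x,u)$ is independent of $u_2$ and of $u_1$. So the image $W$ of $D_{x,u}$ is independent of $u$.

By the choice of $x$, both $e_1$ and $e_2$ are injective on $W$. Thus $W$ meets each $e_i\overline{F_x}$ only in $0$. For $\xi\in e_iF_x$, equation \eqref{affine} now gives
$$\theta_x(\partial)\,\xi\in W\cap e_i\overline{F_x}=0.$$
So $\theta_x=0$ for all $x$ in a dense open set, and $eF_x$ is constant. This completes the proof of Theorem \ref{rigidity}. \qed

\subsection{Proof of Theorem \ref{measures}}
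By Proposition \ref{admissible}(2), the projector $e$ is admissible and $db_{e_i}$ has generic rank $\min(n_i,d)$. The hypothesis on the measures is symmetric in $e_1$ and $e_2$, because $\mu_{e_1+se_2}=\mu_{s^{-1}e_1+e_2}$. Theorem \ref{rigidity}(1) therefore gives $n_1>d$ and $n_2>d$. Both maps $b_{e_i}$ are then generically immersive, and Theorem \ref{rigidity}(2) applies. \qed

\section{Proofs of the main theorems}\label{final}

We first treat the constant part. As in the proofs of Ullmo and Zhang, we pass to a power of $X$, where new endomorphisms become available.

\begin{proposition}\label{constant}
Let $e$ be admissible for $X$. If there is a nonzero projector $e_2\leq e$ with $e_2H\subset H^c$, then $\essmin h_e>0$.
\end{proposition}

\begin{proof}
The affine span of $b_{e_2}(\Xt)$ is stable under $\Gamma$, so by (T) it is all of $e_2H$. Hence there are points $x_1,\dots,x_m\in\Xt$ such that the images of $db_{e_2}$ at these points together span $e_2H$.

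Consider the absolute products $X^m\subset\cA\times\dots\times\cA\to S^m$, with the product polarization. The projector $\tilde e=\operatorname{diag}(e,\dots,e)$ is admissible for $X^m$. Indeed, the deck group is $\Gamma^m$, which gives (T). A line projects into a line in each factor, which gives (L).

The element $e_2$ is self-adjoint with image in $H^c$, so it factors through the constant abelian variety $C$. It therefore defines a real homomorphism from any factor of the product to any other. Let $\tilde e_2$ be the $m\times m$ matrix all of whose entries equal $e_2/m$. It is a projector, $\tilde e_2\leq\tilde e$, and its image is the diagonal copy of $e_2H$. Its Betti map is $\frac1m\sum_ib_{e_2}(x_i)$, which is a submersion at the chosen point.

If $h_e$ had essential minimum $0$ on $X$, then $h_{\tilde e}$ would have essential minimum $0$ on $X^m$. Proposition \ref{dichotomy}(2) would then contradict Theorem \ref{rigidity}(1).
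\end{proof}

\begin{lemma}\label{compact}
Let $\Sigma$ be a closed set of projectors. Suppose that each $e\in\Sigma$ dominates an admissible projector $e'\leq e$ with $\essmin h_{e'}>0$. Then there are $c>0$ and a dense Zariski open $U\subset X$ such that $h_e\geq c\,(1+h)$ on $U(\Qbar)$ for all $e\in\Sigma$.
\end{lemma}

\begin{proof}
Fix $e\in\Sigma$. By Proposition \ref{dichotomy}(1), we have $h_e\geq h_{e'}\geq c_e(1+h)$ on a dense open set $U_e$. If $|f-e|\leq\frac12\sqrt{c_e}$, then Lemma \ref{algebra}(3) gives
$$\sqrt{h_f}\;\geq\;\sqrt{h_e}-|f-e|\sqrt{\hat h}\;\geq\;\tfrac12\sqrt{c_e(1+h)}$$
on $U_e$. Finitely many of these neighborhoods cover the compact set $\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\Sigma$ be the closure of the set of projectors $e_\cB$, where $\cB$ runs over the non-exceptional abelian subschemes of codimension greater than $d$. Fix $e\in\Sigma$. By Lemma \ref{algebra}(2), we can write $e=ue_\cB u^{-1}$ for one such $\cB$ and some $u\in\E^\times$. In particular $e$ has rank greater than $d$, so it is admissible by Proposition \ref{admissible}(2). In view of Lemma \ref{compact} and Lemma \ref{algebra}(4), it suffices to show that $\essmin h_e>0$.

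Suppose first that $\cA/\cB$ is isotrivial. Then $e_\cB H\subset H^c$, and so $eH=ue_\cB H\subset H^c$. Proposition \ref{constant} applies, with $e_2=e$.

Otherwise, $\cB^\perp$ is non-isotrivial and has Picard number at least $2$. The algebra $e_\cB\E e_\cB$ then contains a self-adjoint element that is not a multiple of $e_\cB$. One of its spectral projectors $e_0$ satisfies $0\neq e_0H\subsetneq e_\cB H$. Let $e_1$ be the projector with image $ue_0H$, and put $e_2=e-e_1$. Both are nonzero. If $\essmin h_e=0$, then Proposition \ref{dichotomy}(2) and Theorem \ref{measures} show that $eF_x=ue_\cB F_x$ is independent of $x$. Since $X$ dominates $S$, this makes $\cB^\perp$ isotrivial, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{HB}}
We may assume that $X\neq\Xdeg(t)$. Let $\Sigma$ be the set of all projectors of rank greater than $g-t$, and fix $e\in\Sigma$. Proposition \ref{admissible}(1) provides an admissible $e'\leq e$. We show that $\essmin h_{e'}>0$.

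The rational homology of a Hilbert--Blumenthal factor has dimension $2$ over its totally real field. So we can write $1=\sum_i\epsilon_i$ in $\E$, where each $\epsilon_iH$ either lies in $H^c$ or has real dimension $2$. Let $e_2\leq e'$ be a nonzero projector of least rank, and choose $i$ with $e_2\epsilon_i\neq0$. By Lemma \ref{algebra}(1) and minimality, $e_2H=e_2\epsilon_iH$. Thus either $e_2H\subset H^c$, or $e_2$ has rank $1$.

In the first case, Proposition \ref{constant} applies. In the second case, $b_{e_2}$ is non-constant by (T). Its differential is complex linear, so it is a submersion somewhere. Theorem \ref{rigidity}(1) and Proposition \ref{dichotomy}(2) again give $\essmin h_{e'}>0$.

By Lemma \ref{compact} and Lemma \ref{algebra}(4), there is a $c>0$ such that all the points in question lie in a proper closed subset of $X$. We finish by induction on $d$. Let $X'$ be a positive-dimensional component of this subset. Stratify the closure of $\pi(X')$ by finitely many smooth irreducible varieties, so that each component of the part of $X'$ over a stratum dominates that stratum. The restriction of $\cA$ to a stratum satisfies the hypothesis of the theorem, and flat subgroup schemes restrict to flat subgroup schemes of the same relative dimension. The number $\delta(Y)$ depends only on $Y$, so the degeneracy loci of the pieces of $X'$ lie in $\Xdeg(t)$. The inductive hypothesis applies to each piece of positive dimension. Taking the least of the finitely many constants completes the proof. \qed

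\subsection{Proof of Corollary \ref{Gram}}
Give $\cA=\cJ^m$ the product polarization, and let $X$ be the image of $P=(P_1,\dots,P_m)$. Let $G_s$ denote the Gram matrix at $s$. An orthogonal projection $e\in M_m(\Q)$ of matrix rank $k$ equals $e_\cB$ for an abelian subscheme $\cB$ with $\cA/\cB$ isogenous to $\cJ^k$. By hypothesis, $\cB$ is non-exceptional and has codimension $kg_0>d$. Theorem \ref{main} and Lemma \ref{algebra}(4) give
$$\operatorname{tr}(eG_s)=h_e(P(s))\geq c\,(1+h_S(s))$$
on a dense open set that does not depend on $e$. By continuity, the inequality holds for all real orthogonal projections of matrix rank $k$. Taking $e$ to be the projection to the span of the first $k$ eigenvectors of $G_s$, we obtain
$$k\lambda_k(s)\geq\lambda_1(s)+\dots+\lambda_k(s)\geq c\,(1+h_S(s)).$$
This completes the proof. \qed

\end{document}
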